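\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ln}{\mathcal{L}_n}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\vre}{\varepsilon}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Sphere packings, linear forms and the diagonal group]{Sphere packings, products of linear forms and the diagonal group}
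\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the density of sphere packings in $\R^n$ is exponentially smaller than the best bound which the Cohn--Elkies linear program can give. Applied to invariant measures of the diagonal group, the same method gives a new bound for the minimum of a product of homogeneous linear forms. As consequences, we improve the exponential rate in the Minkowski bound for ideal classes, and show that Odlyzko's unconditional asymptotic bound for root discriminants is not sharp.
\end{abstract}
\maketitle

\section{Introduction}
Denote by $\Ln$ the space of unimodular lattices in $\R^n$, and by $\Delta_n$ the largest density of a packing of $\R^n$ by congruent balls, whose centers need not form a lattice. In this paper we prove one result about measures which satisfy a Poisson summation formula, and use it to obtain upper bounds in two classical problems of the geometry of numbers. The first is the packing problem.

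\begin{theorem}\label{thm: packing}
There is $\delta>0$ such that for all sufficiently large $n$,
\[
\Delta_n\le e^{-\delta n}\left(\frac{e}{2\pi}\right)^{n/2}.
\]
\end{theorem}

For almost fifty years the best exponent was that of Kabatiansky and Levenshtein \cite{KL}, who proved $\Delta_n\le 2^{-(0.599\ldots+o(1))n}$. Afkhami-Jeddi, Cohn, Hartman, de Laat and Tajdini \cite{ACHLT} conjectured that the optimal value of the linear program of Cohn and Elkies \cite{CE} is
\[
\left(\frac{e}{2\pi}+o(1)\right)^{n/2}=2^{-(0.6044\ldots+o(1))n},
\]
and this was recently proved in \cite{OAI}. To our knowledge this is the best previous bound for $\Delta_n$, even for lattice packings. Theorem \ref{thm: packing} shows that the linear program misses the truth by an exponential factor. In particular, for the Hermite constant $\gamma_n\df\sup_{L\in\Ln}\min_{v\in L\smallsetminus\{0\}}\|v\|^2$, which enters the covering radius estimates of \cite[\S5.1]{SW}, we have:

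\begin{corollary}
$\limsup_{n\to\infty}\gamma_n/n<1/\pi^2$.
\end{corollary}

The second problem concerns products of linear forms. Write $n=r_1+2r_2$, identify $\R^n$ with $\R^{r_1}\times\C^{r_2}$, and put
\[
N(v)\df\prod_{j\le r_1}|v_j|\prod_{j>r_1}|v_j|^2,\qquad \Nm(L)\df\inf_{v\in L\smallsetminus\{0\}}N(v).
\]
Below $\gamma$ is Euler's constant, so that $4\pi e^{1+\gamma}=60.83\ldots$ and $4\pi e^\gamma=22.38\ldots$.

\begin{theorem}\label{thm: forms}
There is $\delta>0$ such that for all sufficiently large $n=r_1+2r_2$ and all $L\in\Ln$,
\[
\Nm(L)<e^{-\delta n}\,(4\pi e^{1+\gamma})^{-r_1/2}\,(2\pi e^{\gamma})^{-r_2}.
\]
\end{theorem}

For real forms this gives $\Nm(L)\le 60.83^{-n/2}$. The best previous bound we know for general lattices is that of Rogers \cite{Rogers}, with $32.56$ in place of $60.83$; see \cite{Mulholland} for complex forms. A lattice with $\Nm(L)>0$ has a bounded orbit under the diagonal group. In their work on the inhomogeneous problem, McMullen \cite{McMullen} and Shapira and Weiss \cite{SW} find a well-rounded, respectively stable, lattice in such an orbit closure. We average over the orbit closure instead.

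A fractional ideal $\mathfrak b$ in a number field of discriminant $D$ is a lattice of covolume $2^{-r_2}|D|^{1/2}N(\mathfrak b)$. Apply Theorem \ref{thm: forms} to a multiple of this lattice to find $\alpha\in\mathfrak b$ of small norm, and consider the integral ideal $\alpha\mathfrak b^{-1}$. This gives:

\begin{corollary}\label{cor: fields}
There is $\delta>0$ such that in a number field of sufficiently large degree $n$, signature $(r_1,r_2)$ and discriminant $D$, each ideal class contains an integral ideal of norm at most
\[
e^{-\delta n}\,(4\pi e^{1+\gamma})^{-r_1/2}\,(4\pi e^{\gamma})^{-r_2}\,|D|^{1/2}.
\]
In particular,
\begin{equation}\label{eq: disc}
|D|^{1/n}\ge e^{2\delta}\,(4\pi e^{1+\gamma})^{r_1/n}\,(4\pi e^{\gamma})^{2r_2/n}.
\end{equation}
\end{corollary}

Zimmert \cite{Zimmert} proved the first assertion with the constants $50.7$ and $19.9$. Inequality \eqref{eq: disc} with $1-o(1)$ in place of $e^{2\delta}$ is the unconditional Odlyzko bound, which dates from the 1970s; see \cite{Poitou, Odlyzko}. As far as we know, larger constants were available only under unproved hypotheses such as the generalized Riemann hypothesis.

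Both theorems are proved in the same way. We first show that a configuration which asymptotically attains the bound with $\delta=0$ must \emph{resonate}: certain explicit exponential sums over its points have no exponential cancellation. We then show that these sums do cancel, using correlations of more than two points, which the linear program does not see. We argue by contradiction and do not compute $\delta$. The values which our estimates would give are very small.

\subsection{Acknowledgements}
Our starting point was the paper of Shapira and Weiss \cite{SW}. The ideas of constructing test functions from their Mellin transforms, of choosing them by harmonic extension to a strip, and of checking signs by the saddle point method are taken from \cite{OAI}, although we use no result of that work in the proofs. Zimmert's method \cite{Zimmert} is an earlier relative. In \S\ref{sec: forms} we use van der Corput's method. In \S\ref{sec: packings} we use Vinogradov's treatment of bilinear sums by H\"older's inequality, and a Gaussian version of the double large sieve of Bombieri and Iwaniec \cite{BI}.

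\section{Poisson pairs and resonance}\label{sec: pairs}
Fix a decomposition $\R^n=\R^{d_1}\oplus\cdots\oplus\R^{d_m}$ and put $N(v)\df\prod_j\|v_j\|^{d_j}$. Let $A$ be the group of maps $(v_j)\mapsto(a_jv_j)$ with $a_j>0$ and $\prod a_j^{d_j}=1$. For Theorem \ref{thm: packing} we will take $m=1$, so that $A$ is trivial, and for Theorem \ref{thm: forms} we will take $d_j\in\{1,2\}$.

\begin{definition}
A \emph{Poisson pair} is a pair $(\fn,\fn^*)$ of positive $A$-invariant Radon measures on $\R^n$, on whose supports $N$ is bounded away from zero, such that for all $R>0$,
\begin{equation}\label{eq: poisson}
1+\int e^{-\pi\|v\|^2/R^2}d\fn=R^n\left(1+\int e^{-\pi R^2\|v\|^2}d\fn^*\right)<\infty .
\end{equation}
\end{definition}

We measure the size of a vector by
\[
\ell(v)\df\frac1n\log N(v)-b,\qquad b\df\sum_j\frac{d_j}{2n}\left(\frac{\Gamma'}{\Gamma}\Big(\frac{d_j}2\Big)-\log\pi\right),
\]
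and let $\gap(\fn)$ be the infimum of $\ell$ on the support of $\fn$. Throughout, $s=\sigma+it$. For $\sigma>0$ define $g(s)$, real on the real axis, by
\[
e^{ng(s)}\df\int e^{n(s-1)\ell(v)}e^{-\pi\|v\|^2}dv
=e^{-nb(s-1)}\prod_j\frac{\Gamma(d_js/2)}{\pi^{d_j(s-1)/2}\,\Gamma(d_j/2)} .
\]
Then $g(1)=g'(1)=0$. The integral formula for $(\log\Gamma)''$ gives
\begin{equation}\label{eq: g}
g(s)=\int_0^\infty\big(e^{-s\xi}-e^{-\xi}+(s-1)\xi e^{-\xi}\big)\,d\mu(\xi),
\end{equation}
where
\begin{equation}\label{eq: mu}
d\mu\df\frac1n\sum_j\frac{d\xi}{\xi(1-e^{-2\xi/d_j})},\qquad
\frac{d\xi}{2\xi^2}\le d\mu\le\Big(\frac1{2\xi^2}+\frac1\xi\Big)d\xi .
\end{equation}
Finally we set
\begin{align}
h&\df\int\tanh(\xi/2)\,\xi e^{-\xi}\,d\mu,\label{eq: h}\\
\omega(t)&\df\int\big(1-(1+\tanh(\xi/2))\cos t\xi\big)\,\xi e^{-\xi}\,d\mu,\label{eq: omega}
\end{align}
so that $\omega(0)=-h$.

Consider a sequence of Poisson pairs, one in each dimension $n$ from an infinite set, with arbitrary decompositions. We usually suppress the index $n$. We call the sequence \emph{critical} if
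\[
\gap(\fn)\ge-h-o(1)\qquad\text{as }n\to\infty .
\]

\begin{theorem}\label{thm: resonance}
Any critical sequence has the following properties.
\begin{enumerate}
\item[(i)] If $R_n\to1$, then $\int e^{-\pi\|v\|^2/R_n^2}\,d\fn\le e^{o(n)}$.
\item[(ii)] For each $t_0>0$ there are $z_n\to9-it_0$ and $R_n>0$, with
\[
\log R_n=\omega(t_0)-g'(10)+o(1),
\]
such that $F(v)\df N(v)^{z_n}e^{-\pi\|v\|^2/R_n^2}$ satisfies
\begin{equation}\label{eq: resonance}
\Big|\int F\,d\fn\Big|\ge e^{-o(n)}\int|F(v)|\,dv .
\end{equation}
\end{enumerate}
\end{theorem}

The number $9$ only serves to make $F$ smooth enough. Here is the plan of the proof. We attach a zeta function to a Poisson pair and integrate it against a multiplier, chosen so that $\fn^*$ makes a nonnegative contribution. This gives a lower bound for an integral over a line close to $\sigma=1$ (Proposition \ref{prop: basic}). If the multiplier makes the integrand largest at $t=0$, the best one obtains is $\gap(\fn)\le-h+o(1)$. By allowing a small bump near $t=\pm t_0$ we can make the contribution of all other $t$ too small for a critical sequence. The integral must then come from the bump, and this is \eqref{eq: resonance}.

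\subsection{The zeta function of a pair}
Let $\Phi$ be an integrable function which depends only on the norms $\|v_j\|$. Write $\bar\Phi$ for the density of the image of $\Phi(v)\,dv$ under $\ell$. The map $v\mapsto(\|v_j\|)$ sends $\{N>0\}$ onto $\R_{>0}^m\cong A\times\R$, the last coordinate being $\ell$. The images of $\fn$ and of Lebesgue measure are $A$-invariant, so each is the product of Haar measure with a measure on $\R$. Hence there is a positive measure $\nu$ on $[\gap(\fn),\infty)$ such that
\[
\int\Phi\,d\fn=\int\bar\Phi\,d\nu .
\]
Here $\bar\Phi$ is defined at every point by integration over $A$. Let $k$ be the function $\bar\Phi$ for $\Phi=e^{-\pi\|v\|^2}$, so that $\int k(u)e^{n(s-1)u}du=e^{ng(s)}$. Put
\[
\vartheta(r)\df\int e^{-\pi e^{-2r}\|v\|^2}d\fn=e^{nr}\int k(u-r)\,d\nu(u).
\]
This function is increasing, is $O(e^{nr})$ as $r\to\infty$, and decays faster than any exponential as $r\to-\infty$. For $\sigma>1$ we may therefore define
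\begin{equation}\label{eq: zeta}
\begin{split}
Z(s)&\df n\int e^{-n(s-1)u}d\nu(u),\\
\Lambda(s)&\df e^{ng(s)}Z(s)=n\int\vartheta(r)e^{-nsr}dr .
\end{split}
\end{equation}
Define $\nu^*,\vartheta^*,Z^*,\Lambda^*$ in the same way from $\fn^*$. Using \eqref{eq: poisson} for $r>0$ we find
\[
\Lambda(s)=\frac1{s-1}-\frac1s+n\int_{-\infty}^0\big(\vartheta(r)e^{-nsr}+\vartheta^*(r)e^{-n(1-s)r}\big)dr .
\]
The integral is entire and bounded in vertical strips, and $\Lambda(1-s)=\Lambda^*(s)$.

\subsection{The basic inequality}
For $-1<\sigma<2$ let
\[
H(s)\df\int\left(\frac{\cosh((s-\frac12)\xi)}{\cosh(\xi/2)}-1\right)e^{-\xi}\,d\mu ,
\]
and for $0<\sigma<2$ let $p\df g-H$. Then $H(1-s)=H(s)$ and $H(0)=H(1)=0$. Comparing with \eqref{eq: g} and \eqref{eq: omega} gives
\begin{equation}\label{eq: p}
\re p(1+it)=0,\qquad p'(1+it)=\omega(t).
\end{equation}
By \eqref{eq: mu}, the second and third derivatives of $g$, $H$ and $p$ are bounded on each closed strip of finite width in their domains, uniformly in $n$ and in the decomposition. The same uniformity holds for $h$, $g'(10)$ and each $\omega(t_0)$. We will use this without further comment.

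For a holomorphic function $f$ which is real on the real axis, write
\[
D_f(\sigma,t)\df f(\sigma)-\re f(\sigma+it).
\]
Since $\partial_\sigma D_f=D_{f'}$, we have
\begin{equation}\label{eq: D}
|D_f(\sigma,t)-D_f(\sigma',t)|\le|\sigma-\sigma'|\min\big(2\sup|f'|,\ t^2\sup|f'''|\big),
\end{equation}
where the suprema are over the strip between $\sigma$ and $\sigma'$.

\begin{definition}
A function $\psi$ is \emph{admissible} if it is holomorphic with bounded second derivative in an open vertical strip containing $0\le\sigma\le1$, is real on the real axis, and for some $c_0>0$,
\begin{equation}\label{eq: admissible}
D_\psi(\sigma,t)+\frac{1-\sigma}4\log(1+t^2)\ge c_0t^2\qquad(0\le\sigma\le1,\ t\in\R).
\end{equation}
\end{definition}

\begin{proposition}\label{prop: basic}
Let $\psi$ be admissible, let $\vre>0$ be small enough in terms of $\psi$, and let $\alpha\in\{0,\vre\}$. Put
\[
M(s)\df\frac{s\,e^{n(\psi(s)-H(s))}}{(s+\alpha)(1+\vre-s)} .
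\]
Then $M$ decays like a Gaussian as $|t|\to\infty$ in $-2\vre\le\sigma\le1+2\vre$. For $n\ge n_0(\psi,\vre)$, any Poisson pair in $\R^n$ and any $c\in(1,1+\vre)$,
\begin{equation}\label{eq: basic}
\frac1{2\pi i}\int_{\sigma=c}\Lambda(s)M(1-s)\,ds\ge M(0)-M(1).
\end{equation}
\end{proposition}

We prove this in \S\ref{sec: positivity}. With $G(s)\df p(s)+\psi(1-s)$, the integrand in \eqref{eq: basic} equals
\[
Z(s)\,e^{nG(s)}\,\frac{1-s}{(1+\alpha-s)(s+\vre)},
\]
and by \eqref{eq: p},
\begin{equation}\label{eq: G}
G(1)=\psi(0),\qquad G'(1)=-h-\psi'(0),\qquad D_G(1,t)=D_\psi(0,t).
\end{equation}

\subsection{Critical sequences}
We now deduce Theorem \ref{thm: resonance} from Proposition \ref{prop: basic}. The first step says that a critical sequence has no excess of mass at any scale.

\begin{lemma}\label{lem: excess}
For a critical sequence and each fixed $\sigma>1$,
\[
Z(\sigma)\le e^{n((\sigma-1)h+o(1))}.
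\]
\end{lemma}

\begin{proof}
Let $\eta>0$ and $\psi(s)=\eta(s-\frac12)^2+3\eta s$. Then $D_\psi=\eta t^2$, so $\psi$ is admissible, and $G'(1)=-h-2\eta$. By \eqref{eq: D} and \eqref{eq: G}, for all small $\vre$,
\[
D_G(1+2\vre,t)\ge\eta t^2/2,\qquad G(1+2\vre)\le G(1+\vre)-\vre(h+\eta).
\]
Apply \eqref{eq: basic} with $\alpha=\vre$, so that $M(0)=0$, and move the line of integration to $\sigma=1+2\vre$, across the pole at $1+\vre$. This gives
\[
\frac{\vre}{1+2\vre}Z(1+\vre)e^{nG(1+\vre)}\le\frac{e^{n\psi(1)}}{\vre(1+\vre)}+C\,Z(1+2\vre)e^{nG(1+2\vre)},
\]
with $C$ independent of $n$. As $\nu$ is supported on $[-h-o(1),\infty)$, we have
\begin{equation}\label{eq: monotone}
Z(\sigma)\le e^{n(\sigma-1-\vre)(h+o(1))}Z(1+\vre)\qquad(\sigma\ge1+\vre).
\end{equation}
So for large $n$ the last term above is at most half of the left side. Since $\psi(1)-G(1+\vre)=3\eta+O(\vre)$, we get $Z(1+\vre)\le e^{4\eta n}$ for small $\vre$ and large $n$. Now use \eqref{eq: monotone} again and let $\eta\to0$.
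\end{proof}

Next we construct the multiplier with a bump.

\begin{lemma}\label{lem: bump}
Let $0<\delta_1<t_0$ and $J=(t_0-\delta_1,t_0+\delta_1)$. There are $\beta>0$, $w\in(0,\delta_1)$ and a function $\psi_0$, holomorphic in $-w<\sigma<2$ with $\psi_0''$ bounded on closed substrips, such that:
\begin{enumerate}
\item[(a)] $\psi_0(0)>\psi_0(1)$ and $\psi_0'(0)\ge\beta$;
\item[(b)] $D_{\psi_0}(0,t)\ge\beta t^2/2$ whenever $|t|\notin J$;
\item[(c)] $\eta\psi_0$ is admissible for all small $\eta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\ge0$ let
\[
K_w(s)\df\cot\frac{\pi(s+w+it_0)}{2(1+w)}+\cot\frac{\pi(s+w-it_0)}{2(1+w)} .
\]
Then $\re K_w=0$ on the line $\sigma=1$. Also $\re K_0=0$ on the line $\sigma=0$ away from the poles $\pm it_0$, and
\[
4\beta\df K_0'(0)=\frac{\pi}{\sinh^2(\pi t_0/2)}>0 .
\]
As $w\to0$, we have $K_w\to K_0$ uniformly in a complex neighborhood of $0$ and uniformly on $\{it:|t|\notin J\}$. Hence $K_w(0)\to0$, $K_w'(0)\to4\beta$, and $t^{-2}D_{K_w}(0,t)\to0$ uniformly for $|t|\notin J$. So (a) and (b) hold for
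\[
\psi_0(s)\df K_w(s)+\beta(s-1)^2
\]
if $w$ is small. Fix such a $w$. By \eqref{eq: D} with $\sigma'=1$,
\[
|D_{K_w}(\sigma,t)|\le C(1-\sigma)\log(1+t^2)\qquad(0\le\sigma\le1).
\]
Thus $\eta\psi_0$ satisfies \eqref{eq: admissible}, with $c_0=\eta\beta$, once $4C\eta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: resonance} assuming Proposition \ref{prop: basic}]
Since $\vartheta$ is increasing, \eqref{eq: zeta} gives $\vartheta(r)\le\sigma e^{n\sigma r}\Lambda(\sigma)$. Assertion (i) follows from Lemma \ref{lem: excess} by taking $\sigma$ close to $1$.

For (ii) we localize the zeta function. Let $k_*$ be the probability density $k(u)e^{9nu-ng(10)}$, translated by $-g'(10)$ so as to have mean zero. By \eqref{eq: mu} we have $g''\le1$ on $[9,11]$, so
\begin{equation}\label{eq: chernoff}
\int k_*(u)e^{nzu}du=e^{n(g(10+z)-g(10)-zg'(10))}\le e^{nz^2}\qquad(-1\le z\le1).
\end{equation}
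Put
\[
Z_x(s)\df n\int k_*(u-x)e^{-n(s-1)u}d\nu(u),
\]
so that $Z=\int Z_x\,dx$ for $\sigma>1$. If $R=e^{x-g'(10)}$ and $\Phi(v)=e^{n(10-s)\ell(v/R)}e^{-\pi\|v\|^2/R^2}$, then
\[
Z_x(s)=nR^{-ns}e^{-ng(10)}\int\Phi\,d\fn,\qquad\int|\Phi|\,dv=R^ne^{ng(11-\sigma)} .
\]
The function $\Phi$ is a constant multiple of $N(v)^{10-s}e^{-\pi\|v\|^2/R^2}$. So it is enough to find $x_n=\omega(t_0)+o(1)$ and $s_n\to1+it_0$ with $|Z_{x_n}(s_n)|\ge e^{-o(n)}$. If this is impossible, then after passing to a subsequence there is $\delta\in(0,1/4)$ such that
\begin{equation}\label{eq: saving}
|Z_x(s)|\le e^{-\delta n}\quad\text{whenever}\quad|x-\omega(t_0)|\le\delta,\ \ |s-1-it_0|\le\delta .
\end{equation}

We choose parameters, all independent of $n$, in the following order. Take $\delta_1<\min(\delta,t_0)/2$ such that $|p'(s)-\omega(t_0)|\le\delta/8$ for $|s-1-it_0|\le2\delta_1$. Let $J,\beta,w,\psi_0$ be as in Lemma \ref{lem: bump}, and put $z_0=w/4$. Let $\psi=\eta\psi_0$ with $\eta$ small, let $\vre$ be as in Proposition \ref{prop: basic}, and let $c=1+\rho$ with $0<\rho<\min(\vre,z_0)$ small compared to $\eta$. By \eqref{eq: D}, \eqref{eq: G} and Lemma \ref{lem: bump}, we can arrange that
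\begin{align}
|G'(s)-\omega(t_0)|&\le\delta/4&&(|\sigma-c|\le z_0,\ t\in\bar J),\label{eq: c1}\\
\re G(c+it)&\le G(c)+z_0\delta/2&&(t\in J),\label{eq: c2}\\
\re G(c+it)&\le G(c)-\eta\beta t^2/4&&(|t|\notin J),\label{eq: c3}\\
G(c)&\le\psi(0)-\rho h-\rho\eta\beta/2 .\label{eq: c4}
\end{align}
Since $\psi(0)>\psi(1)$, Proposition \ref{prop: basic} with $\alpha=0$ gives
\begin{equation}\label{eq: lower}
\frac1{2\pi i}\int_{\sigma=c}Z(s)e^{nG(s)}\frac{ds}{s+\vre}\ge\frac{1-o(1)}{1+\vre}\,e^{n\psi(0)} .
\end{equation}
We will show that the left side is $o(e^{n\psi(0)})$. Put $E\df Z(c)e^{nG(c)}$. By Lemma \ref{lem: excess} and \eqref{eq: c4}, $E=o(e^{n\psi(0)})$. By \eqref{eq: c3}, the range $|t|\notin J$ contributes $O(E)$. By complex conjugation, only the range $t\in J$ remains.

Write $Z=Z^-+Z^0+Z^+$, where the three terms are the integrals of $Z_x$ over $x<\omega(t_0)-\delta$, over $|x-\omega(t_0)|\le\delta$ and over $x>\omega(t_0)+\delta$. By \eqref{eq: saving}, \eqref{eq: c2} and \eqref{eq: c4}, the term $Z^0$ contributes $O(e^{n(\psi(0)-\delta/2)})$.

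For $0\le z\le z_0$, Markov's inequality and \eqref{eq: chernoff} give
\[
\int_{x<\omega(t_0)-\delta}k_*(u-x)\,dx\le e^{n(z^2-z(u-\omega(t_0)+\delta))},
\]
and therefore $|Z^-(c-z+it)|\le e^{n(z^2+z\omega(t_0)-z\delta)}Z(c)$. Using \eqref{eq: c1} and $z_0\le\delta/4$ we obtain
\[
\big|Z^-(s)e^{nG(s)}\big|\le Z(c)\,e^{n(\re G(c+it)-z\delta/2)}\qquad(s=c-z+it,\ t\in\bar J).
\]
Replace the segment $c+i\bar J$ by the other three sides of the rectangle $[c-z_0,c]+i\bar J$. The last bound is at most $E$ on the horizontal sides by \eqref{eq: c3}, and on the vertical side by \eqref{eq: c2}. So $Z^-$ contributes $O(E)$. The same argument with the rectangle $[c,c+z_0]+i\bar J$ applies to $Z^+$. This contradicts \eqref{eq: lower}.
\end{proof}

\section{Positivity of the test functions}\label{sec: positivity}
This section contains the proof of Proposition \ref{prop: basic}. We say that a function on a vertical strip is \emph{of positive type} if it equals $\int e^{nsu}\,d\lambda(u)$ there, for a positive measure $\lambda$ on $\R$. A product of such functions is again of positive type. The point is to show that $e^{ng}M$ is of positive type in $0<\sigma<1+\vre$. For a small $a>0$ we put
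\[
f(s)\df g(s+a)-H(s)+\psi(s)
\]
and treat the two factors in
\begin{equation}\label{eq: factor}
e^{ng(s)}M(s)=\Big(s\,e^{n(g(s)-g(s+a))}\Big)\cdot\frac{e^{nf(s)}}{(s+\alpha)(1+\vre-s)}
\end{equation}
separately.

\begin{lemma}\label{lem: first factor}
If $n\ge2/a$, the first factor in \eqref{eq: factor} is of positive type in $\sigma>0$.
\end{lemma}

\begin{proof}
By \eqref{eq: g}, its logarithmic derivative is
\[
-\int_0^\infty e^{-s\xi}\Big(\sum_j\frac{1-e^{-a\xi}}{1-e^{-2\xi/d_j}}-1\Big)d\xi .
\]
By concavity of $1-e^{-x}$, the $j$th summand is at least $\min(1,ad_j/2)$, so the sum is at least $1$. A positive function $y$ on $(0,\infty)$ with $-y'/y$ completely monotone is itself completely monotone, by Leibniz's rule and induction. Now apply Bernstein's theorem.
\end{proof}

\begin{lemma}\label{lem: ridge}
If $a$ is small enough in terms of $\psi$, then
\[
D_f(\sigma,t)\ge c_0t^2/2\qquad(-a/2\le\sigma\le1+a,\ t\in\R).
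\]
\end{lemma}

\begin{proof}
In this range $\cosh((\sigma-\frac12)\xi)\le e^{a\xi}\cosh(\xi/2)$. Hence
\begin{align*}
D_{f-\psi}(\sigma,t)&\ge\int(1-\cos t\xi)\big(e^{-(\sigma+a)\xi}-e^{-(1-a)\xi}\big)d\mu\\
&\ge(1-\sigma-2a)\int(1-\cos t\xi)\,\xi e^{-(1-a)\xi}d\mu .
\end{align*}
By \eqref{eq: mu}, for $a\le1/4$ the last integral lies between $\frac14\log(1+t^2)$ and $3t^2$. Let $\bar\sigma$ be the point of $[0,1]$ nearest to $\sigma$. Then $1-\sigma-2a\ge1-\bar\sigma-3a$. By \eqref{eq: D}, $D_\psi(\sigma,t)=D_\psi(\bar\sigma,t)+O(at^2)$. So \eqref{eq: admissible} gives $D_f(\sigma,t)\ge(c_0-O(a))t^2$.
\end{proof}

We fix such an $a$ and assume from now on that $\vre\le a/4$.

\begin{lemma}\label{lem: second factor}
For $n\ge n_0(\psi,\vre)$, the second factor in \eqref{eq: factor} is of positive type in $-\alpha<\sigma<1+\vre$.
\end{lemma}

\begin{proof}
Let $\sigma_-=-a/2$ and $\sigma_+=1+a$. By Lemma \ref{lem: ridge}, $f''\ge c_0$ on $[\sigma_-,\sigma_+]$, and the real function
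\[
Y(u)\df\frac n{2\pi}\int e^{n(f(\sigma+it)-(\sigma+it)u)}dt
\]
does not depend on $\sigma\in[\sigma_-,\sigma_+]$. For all such $\sigma$,
\begin{equation}\label{eq: Y}
|Y(u)|\le C\sqrt n\,e^{n(f(\sigma)-\sigma u)},
\end{equation}
and $\int Y(u)e^{nsu}du=e^{nf(s)}$ for $\sigma_-<\sigma<\sigma_+$.

Take $u=f'(\sigma)$ and substitute $t=y/\sqrt n$. After removing the factor $e^{n(f(\sigma)-\sigma u)}$, the integrand is $\exp(-f''(\sigma)y^2/2+O(|y|^3/\sqrt n))$, and its modulus is at most $e^{-c_0y^2/2}$. So its integral over $y$ is $(2\pi/f''(\sigma))^{1/2}+o(1)$, uniformly in $\sigma$ and in the decomposition. It follows that for large $n$,
\[
Y>0\quad\text{on}\quad I\df[f'(\sigma_-),f'(\sigma_+)].
\]

Now let $\sigma\in\{-\alpha,1+\vre\}$. Apply \eqref{eq: Y} with $\sigma_-$ to the left of $I$ and with $\sigma_+$ to the right of $I$. Since $f''\ge c_0$, this gives
\[
\int_{\R\smallsetminus I}|Y(u)|e^{n\sigma u}du\le C\sum_\pm e^{n(f(\sigma_\pm)+(\sigma-\sigma_\pm)f'(\sigma_\pm))}=o(e^{nf(\sigma)}).
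\]
Hence for large $n$,
\begin{equation}\label{eq: tails}
\int_{\R\smallsetminus I}|Y(u)|e^{n\sigma u}du\le\frac12\int_IY(u)e^{n\sigma u}du\qquad(\sigma=-\alpha,\ 1+\vre).
\end{equation}

Let $B(u)=\min(e^{n\alpha u},e^{-n(1+\vre)u})$. Then $\int B(u)e^{nsu}du$ is a positive multiple of $(s+\alpha)^{-1}(1+\vre-s)^{-1}$. So we must show that $\int Y(u)B(x-u)\,du\ge0$ for each $x$. The function $u\mapsto B(x-u)e^{n\alpha u}$ is nondecreasing. By \eqref{eq: tails} with $\sigma=-\alpha$, the part of the integral to the left of $I$ is therefore at most half of the part over $I$ in absolute value. The function $u\mapsto B(x-u)e^{-n(1+\vre)u}$ is nonincreasing, so \eqref{eq: tails} with $\sigma=1+\vre$ gives the same bound for the part to the right of $I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: basic}]
The decay of $M$ follows from Lemma \ref{lem: ridge}, since $\re g(s+a)=O(1+|t|)$ by Stirling's formula. Move the line of integration in \eqref{eq: basic} to $\sigma=1-c$, across the poles of $\Lambda$, and use the functional equation. The left side of \eqref{eq: basic} becomes
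\[
M(0)-M(1)+n\int e^{nu}\left(\frac1{2\pi i}\int_{\sigma=c}e^{ng(s)}M(s)e^{-nsu}ds\right)d\nu^*(u).
\]
By Lemmas \ref{lem: first factor} and \ref{lem: second factor} and Fourier inversion, the expression in parentheses is nonnegative.
\end{proof}

\section{Bounds on products of linear forms}\label{sec: forms}
In this section all $d_j$ are $1$ or $2$. The following estimate is uniform in the dimension.

\begin{lemma}\label{lem: vdc}
For any $C_0\ge1$ and $\eta>0$ there is $R_0$ with the following property. Suppose $R\ge R_0$, $8\le\re z\le10$ and $C_0^{-1}\le|\im z|/R^2\le C_0$. Then for any $n$ and any $L\in\Ln$ with $\Nm(L)\ge C_0^{-n}$, the function $F(v)=N(v/R)^ze^{-\pi\|v\|^2/R^2}$ satisfies
\[
\Big|\sum_{v\in L}F(v)\Big|\le(\eta R)^n .
\]
\end{lemma}

\begin{proof}
Constants denoted by $C$ depend only on $C_0$. By the inequality of arithmetic and geometric means, $\|v\|^2\ge\frac n2N(v)^{2/n}$. So $L$ has minimal distance at least $\sqrt n/C$, and comparing volumes gives $\sum_Le^{-\pi\|v\|^2}\le C^n$. By Poisson summation the same bound holds for any translate of $L$ or of the dual lattice $L^*$. Thus a unit cube contains at most $C^n$ points of either lattice. For a function $f$ on $\R^d$ write $\|f\|_W\df\sum_{q\in\Z^d}\sup_{q+[0,1]^d}|f|$. We have shown that
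\begin{equation}\label{eq: amalgam}
\sum_{v\in L\cup L^*}\prod_j|f_j(v_j)|\le C^n\prod_j\|f_j\|_W .
\end{equation}

Let $Q\ge1$ be a constant to be chosen, and assume $R\ge2Q$. By averaging, some cube $x+[0,Q]^n$ meets $L$ in a set $\mathcal Q$ of at least $Q^n$ points. If $S$ denotes the sum in the lemma, then $|\mathcal Q|S=\sum_{v\in L}\sum_{q\in\mathcal Q}F(v+q)$. Apply the Cauchy--Schwarz inequality with the weight $e^{-\|v+x\|^2/R^2}$, whose sum over $L$ is at most $(CR)^n$. This gives
\[
|\mathcal Q|^2|S|^2\le(CR)^n\sum_{q,q'\in\mathcal Q}\Big|\sum_{v\in L}F(v+q-q')\overline{F(v)}\,e^{\|v-(q'-x)\|^2/R^2}\Big| .
\]
The inner summand is a product over the blocks. For $d\in\{1,2\}$ and $k,l\in\R^d$ with $\|k\|\le2Q$ and $\|l\|\le R$, let $\Phi_{k,l}$ be the factor corresponding to a block in which $q-q'$ and $q'-x$ have components $k$ and $l$. Put
\[
\chi(k)\df R^{-d}\sup_{l}\|\widehat\Phi_{k,l}\|_W .
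\]
We claim that
\begin{equation}\label{eq: claim}
\chi(k)\le C(1+\|k\|)^3,\qquad\sup_{\|k\|\le2Q}\|k\|^d\chi(k)\longrightarrow0\quad\text{as }R\to\infty .
\end{equation}

Granting this, Poisson summation and \eqref{eq: amalgam} give
\[
|S|^2\le(CR^2/Q)^n\sum_{k\in L\cap[-Q,Q]^n}\ \prod_j\chi(k_j).
\]
The term $k=0$ is at most $C^n$. There are at most $(CQ)^n$ other terms. Each of them has $N(k)\ge C_0^{-n}$, so it is at most $C_0^n\prod_j\|k_j\|^{d_j}\chi(k_j)$. There are at least $n/2$ blocks, so by \eqref{eq: claim} these terms sum to at most $1$ once $R$ is large in terms of $C_0$ and $Q$. Then $|S|^2\le(CR^2/Q)^n$, and the lemma follows by choosing $Q$ large.

It remains to prove \eqref{eq: claim}. Write $\Phi_{k,l}(Ru)=a(u)e^{i\phi(u)}$, where
\begin{align*}
a(u)&=\big(\|u+k/R\|\,\|u\|\big)^{d\re z}\,e^{-\pi\|u+k/R\|^2-\pi\|u\|^2+\|u-l/R\|^2},\\
\phi(u)&=d\,\im z\,\big(\log\|u+k/R\|-\log\|u\|\big).
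\end{align*}
With $r=\min(1,\|u\|,\|u+k/R\|)$, we have $|\nabla^ja|\le Cr^{8-j}e^{-\|u\|^2}$ for $0\le j\le3$, and $|\nabla^j\phi|\le CR\|k\|r^{-j-1}$ for $1\le j\le3$. So $\Phi_{k,l}$ is of class $C^3$, and its derivatives of order at most $3$ at $v$ are bounded by $C(1+\|k\|)^3e^{-\|v\|^2/R^2}$. Consequently
\begin{equation}\label{eq: decay}
R^{-d}|\widehat\Phi_{k,l}(\xi)|\le C(1+\|k\|)^3(1+\|\xi\|)^{-3}.
\end{equation}
Since $d\le2$, this proves the first assertion in \eqref{eq: claim}.

For the second, in view of \eqref{eq: decay}, it suffices to show that
\[
R^{-d}\widehat\Phi_{k,l}(\xi)=\int a(u)\,e^{i\phi(u)-2\pi iR\langle\xi,u\rangle}du\longrightarrow0,
\]
uniformly in $\xi,l,z$ and in $k$ bounded away from $0$. As $|a|\le Ce^{-\|u\|^2}$, we may insert a smooth cutoff supported in a fixed compact subset of $\R^d\smallsetminus\{0\}$. There
\[
\frac{\phi(u)}R=\frac{d\,\im z}{R^2}\,\frac{\langle k,u\rangle}{\|u\|^2}+O(1/R),
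\]
and the same holds for the derivatives of any fixed order. The Hessian of $\langle k,u\rangle/\|u\|^2$ has norm $2\|k\|/\|u\|^3$, so it vanishes nowhere. After a partition of unity, van der Corput's second derivative test in a suitable direction \cite[Chapter VIII, \S1]{Stein} bounds the integral by $O(R^{-1/2})$, with the required uniformity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: forms}]
In \eqref{eq: h}, a block of dimension $1$ contributes $\frac1n\int_0^\infty\frac{d\xi}{4\cosh^2(\xi/2)}=\frac1{2n}$, and a block of dimension $2$ contributes $\frac1n\int_0^\infty\frac{d\xi}{e^\xi+1}=\frac{\log2}n$. Since $\Gamma'/\Gamma$ takes the values $-\gamma-\log4$ and $-\gamma$ at $1/2$ and $1$,
\[
e^{n(b-h)}=(4\pi e^{1+\gamma})^{-r_1/2}(2\pi e^\gamma)^{-r_2}.
\]
So if the theorem fails, then for infinitely many $n$ there is $L\in\Ln$ with $\Nm(L)\ge e^{n(b-h-o(1))}$.

The same lower bound holds on $X\df\overline{AL}$, and $X$ is compact by Mahler's criterion. Since $A$ is abelian, $X$ carries an $A$-invariant probability measure. With respect to this measure, let $\fn$ and $\fn^*$ be the averages over $L'\in X$ of the counting measures on $L'\smallsetminus\{0\}$ and $L'^*\smallsetminus\{0\}$. The dual lattices also form a compact $A$-invariant set. A vector with small $N(v)$ has a short image under $A$, so $N$ is bounded away from zero on the support of $\fn^*$. By Poisson summation $(\fn,\fn^*)$ is a Poisson pair, and these pairs form a critical sequence.

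We have $|\re H'(1+it)|\le h$. So \eqref{eq: p} and Stirling's formula give $\omega(t)=\frac12\log t+O(1)$ for $t\ge1$, with an absolute constant. Hence there is an absolute $C_0$ such that for each $t_0\ge1$ and all large $n$, the numbers in Theorem \ref{thm: resonance}(ii) satisfy $C_0^{-1}\le|\im z_n|/R_n^2\le C_0$, and $\Nm\ge C_0^{-n}$ on $X$. With $F$ normalized as in Lemma \ref{lem: vdc} we have $\int|F|\,dv\ge(c_1R_n)^n$ for an absolute $c_1>0$. Take $\eta=c_1/2$, and take $t_0$ so large that $R_n\ge R_0$. Averaging Lemma \ref{lem: vdc} over $X$ gives $|\int F\,d\fn|\le2^{-n}\int|F|\,dv$, contrary to \eqref{eq: resonance}.
\end{proof}

\section{Bounds on sphere packings}\label{sec: packings}
Here $m=1$. Periodic packings come arbitrarily close to the density $\Delta_n$; see \cite[Appendix A]{CE}. So let $P\subset\R^n$ be a finite union of translates of a lattice $L$, scaled to have one point per unit volume, and let $\lambda$ be its minimal distance. The corresponding packing has density $\big((1+o(1))\lambda\sqrt{\pi e/(2n)}\big)^n$. We suppose that Theorem \ref{thm: packing} is false. Then for infinitely many $n$ there is such a set with
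\begin{equation}\label{eq: lambda}
\lambda\ge(1-o(1))\frac{\sqrt n}\pi .
\end{equation}
We will show that the squared distances in $P$ then correlate with an arithmetic progression of difference greater than $2$, and that this is impossible. The difference $2$ itself occurs for even unimodular lattices, so the estimates cannot afford to lose an exponential factor.

We write $e(x)=e^{2\pi ix}$ and $\varphi_w(x)\df w^{-n/2}e^{-\pi\|x\|^2/w}$. Thus $\varphi_w*\varphi_{w'}=\varphi_{w+w'}$.

\subsection{Resonance of the squared distances}
With averages taken over $x\in P/L$, put
\[
\fn\df\avg_x\sum_{x'\in P\smallsetminus\{x\}}\delta_{x'-x},\qquad
\fn^*\df\sum_{\xi\in L^*\smallsetminus\{0\}}\big|\avg_xe(\langle\xi,x\rangle)\big|^2\,\delta_\xi .
\]
This is a Poisson pair. As $n\to\infty$ we have $b=\frac12\log\frac n{2\pi}+o(1)$, $g'(10)\to\frac12\log10$ and $d\mu\to d\xi/(2\xi^2)$. By dominated convergence,
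\begin{gather*}
h\to\frac12\int_0^\infty\tanh(\xi/2)e^{-\xi}\frac{d\xi}\xi=\frac12\log\frac\pi2,\\
\omega'(t)\to\int_0^\infty\frac{\sin t\xi}{e^\xi+1}\,d\xi=\frac1{2t}-\frac\pi{2\sinh\pi t}.
\end{gather*}
So \eqref{eq: lambda} says that the sequence is critical. Since $\omega(0)=-h$, we also get
\begin{equation}\label{eq: omega limit}
e^{2\omega(t)}\to t\coth(\pi t/2).
\end{equation}

By Theorem \ref{thm: resonance}(i) with $R_n=2^{1/n}$, the average over $x$ of $\sum_{x'\in P}e^{-\pi\|x-x'\|^2/R_n^2}$ is at most $B/2$, for some $B=e^{o(n)}$. Delete the points for which this sum exceeds $B$. At least half of the points remain, and we restore the density by contracting by a factor between $2^{-1/n}$ and $1$. This preserves \eqref{eq: lambda}. So we may assume that
\begin{equation}\label{eq: pruned}
\sum_{x'\in P}\varphi_1(x-x')\le B=e^{o(n)}\qquad\text{for all }x\in P .
\end{equation}

Put $w_0\df2\coth2\pi>2$ and
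\[
S(\theta)\df\avg_x\sum_{x'\in P}\varphi_{2w_0}(x-x')\,e^{\pi i\theta\|x-x'\|^2}.
\]
By \eqref{eq: poisson}, $\avg_x\sum_{x'}\varphi_w(x-x')$ decreases with $w$, so $|S(\theta)|\le B$.

\begin{lemma}\label{lem: theta}
There are $\theta_n\to\theta_0\df\tanh2\pi<1$ with $|S(\theta_n)|\ge e^{-o(n)}$.
\end{lemma}

\begin{proof}
Let $F$ be given by Theorem \ref{thm: resonance}(ii) with $t_0=4$, and let $y=1/(2w_0)$. By \eqref{eq: omega limit}, $R_n^{-2}\to10y$. Put $\beta=R_n^{-2}-y$, $\alpha=\re z_n$ and $\zeta=1+nz_n/2$, so that $\beta\to9y$ and $\alpha\to9$. Fourier inversion for the function $r^{\zeta-1}e^{-\pi\beta r}$ on $r\ge0$ gives
\[
F(v)=\int_\R a(\theta)\,e^{\pi i\theta\|v\|^2-\pi y\|v\|^2}d\theta,\qquad a(\theta)\df\frac{\Gamma(\zeta)}{2(\pi(\beta+i\theta))^\zeta}.
\]
Since $F(0)=0$, it follows that $\int F\,d\fn=y^{-n/2}\int a(\theta)S(\theta)\,d\theta$. We have
\[
\frac d{d\theta}\log|a(\theta)|=-\re\zeta\cdot\frac{\theta-\theta_*}{\beta^2+\theta^2},\qquad\theta_*\df\beta\,\frac{\im\zeta}{\re\zeta}\to-4y=-\theta_0 .
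\]
So for each $\delta>0$, the integral of $|a|$ over $|\theta-\theta_*|>\delta$ is exponentially small compared to $|a(\theta_*)|=\max|a|$. By Stirling's formula,
\begin{align*}
|a(\theta_*)|&=e^{o(n)}\Big(\frac n{2\pi e}\Big)^{n\alpha/2}\Big(\frac\alpha\beta\Big)^{n\alpha/2},\\
\int|F|\,dv&=e^{o(n)}\Big(\frac n{2\pi e}\Big)^{n\alpha/2}\big((\alpha+1)R_n^2\big)^{n(\alpha+1)/2}.
\end{align*}
Both $\alpha/\beta$ and $(\alpha+1)R_n^2$ tend to $1/y$, so $\int|F|\,dv=e^{o(n)}y^{-n/2}|a(\theta_*)|$. Now \eqref{eq: resonance} and $|S|\le B$ imply $\sup_{|\theta-\theta_*|\le\delta}|S(\theta)|\ge e^{-o(n)}$ for each $\delta>0$. The lemma follows because $|S|$ is even.
\end{proof}

\subsection{The smoothed density}
For $\re w>0$ let $\rho_w(z)\df\sum_{x\in P}\varphi_w(x-z)$. We regard it as a function on $\R^n/L$, equipped with its Haar probability measure. We call a sequence of numbers \emph{negligible} if it is $O(e^{-cn})$ for some $c>0$.

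\begin{lemma}\label{lem: density}
The following hold for all large $n$.
\begin{enumerate}
\item[(a)] $\|\rho_w\|_2^2\le B$ if $\re w\ge1/2$.
\item[(b)] $\|\rho_w\|_\infty\le B(1-\frac1{4w})^{-n/2}$ if $w\ge1$.
\item[(c)] $\sum_{x\in P}e^{-3\pi\|x-z\|^2}\le2$ for all $z$.
\item[(d)] For each fixed $\vre>0$, the integral of $\rho_{w_0}^2$ over $\{\rho_{w_0}>e^{\vre n}\}$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
By Parseval's identity, $\|\rho_w\|_2^2\le\|\rho_{1/2}\|_2^2=\avg_x\sum_{x'}\varphi_1(x-x')$. This gives (a).

The functions $\varphi_{1/2}(\cdot-x)$, $x\in P$, have Gram matrix $(\varphi_1(x-x'))$ in $L^2(\R^n)$. By \eqref{eq: pruned} and Schur's test its norm is at most $B$. Hence $\sum_x|\langle\varphi_{1/2}(\cdot-x),f\rangle|^2\le B\|f\|^2$ for all $f$. For $f=\varphi_{2w-1/2}(\cdot-z)$ this reads $(4w)^{-n/2}\rho_w(z)\le B(4w-1)^{-n/2}$, which is (b).

At most one point of $P$ is at distance less than $\lambda/2$ from $z$. So the sum in (c) is at most $1+e^{-\pi\lambda^2/2}\rho_1(z)$. Now (c) follows from (b) and \eqref{eq: lambda}, since $\frac1{2\pi}>\frac12\log\frac43$.

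For (d), take $V>w_0$ and expand $\rho_{V-\zeta(V-1/2)}=\sum_jf_j\zeta^j$. By (a) and Cauchy's formula on $|\zeta|=1$, we have $\|f_j\|_2\le\sqrt B$. For complex $w$,
\[
|\varphi_w|=\Big(\frac{|w|}{\re w}\Big)^{n/2}\varphi_{|w|^2/\re w}.
\]
So if $V$ is large and $r$ is small in terms of $\vre$, then (b) bounds our function by $e^{\vre n/2}$ on $|\zeta|=r$. Thus $\|f_j\|_\infty\le e^{\vre n/2}r^{-j}$. Now $\rho_{w_0}=\sum f_j\zeta_0^j$ for a fixed $\zeta_0\in(0,1)$. For small $\eta>0$ and large $n$, the terms with $j\le\eta n$ sum to at most $\frac12e^{\vre n}$ in absolute value. The sum of the remaining terms has negligible $L^2$ norm, and its absolute value is at least $\rho_{w_0}/2$ on $\{\rho_{w_0}>e^{\vre n}\}$.
\end{proof}

\subsection{Cancellation in bilinear sums}
We need a form of the double large sieve with an asymptotically exact constant.

\begin{lemma}\label{lem: sieve}
Let $\theta,T,V>0$ with $T\le\theta^2V$. Let $\tau$ be a positive measure on $\R^n$ of mass at most $1$, such that
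\[
\int e^{-\pi T\|u-u'\|^2}d\tau(u')\le K\varphi_V(u)\qquad\text{for all }u.
\]
Then
\[
\Big|\iint e(\theta\langle u,u'\rangle)\,d\tau(u)\,d\tau(u')\Big|\le K\Big(\theta+\frac1{4\theta V^2}\Big)^{n/2}.
\]
\end{lemma}

\begin{proof}
Let $\kappa=\theta+1/(4\theta V^2)$, $\alpha=2V\theta\kappa$ and $a_u(x)=(2\alpha)^{n/4}e^{-\pi\alpha\|x-u\|^2}$. By Plancherel's theorem, the bilinear form
\[
\mathcal B(f,f')\df\kappa^{n/2}\iint f(x)f'(x')\,e(\kappa\langle x,x'\rangle)\,dx\,dx'
\]
has norm $1$ on $L^2(\R^n)$. Evaluating a Gaussian integral gives
\[
\kappa^{n/2}\,\mathcal B(a_u,a_{u'})=e(\theta\langle u,u'\rangle)\sqrt{\varphi_V(u)\varphi_V(u')} .
\]
So the integral in the lemma is $\kappa^{n/2}\mathcal B(f,f)$, where $f=\int\varphi_V(u)^{-1/2}a_u\,d\tau(u)$. We have $\langle a_u,a_{u'}\rangle=e^{-\pi\alpha\|u-u'\|^2/2}$ and $\alpha/2\ge T$. By the inequality of arithmetic and geometric means and symmetry,
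\[
\|f\|^2\le\iint\frac{e^{-\pi T\|u-u'\|^2}}{\varphi_V(u)}\,d\tau(u')\,d\tau(u)\le K .\qedhere
\]
\end{proof}

The lemma gives cancellation only when $V$ is large in terms of $1-\theta$. We will enlarge $V$ by passing to sums of many points of $P$.

For sequences of finite positive measures, write $\tau\preccurlyeq\tau'$ if for each $\vre>0$ we have $\tau\le e^{\vre n}\tau'+\tau''$ with $\tau''$ of negligible mass. We identify a density with the measure it defines. The following facts are immediate from the definition.
\begin{itemize}
\item The relation is transitive, and is preserved by convolution with probability measures.
\item If $\tau\preccurlyeq\tau'$, then sets of negligible $\tau'$-measure have negligible $\tau$-measure.
\item If $f\ge0$ and $\int f^2d\tau\le e^{o(n)}$, then $f\tau\preccurlyeq\tau$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm: packing}]
Since $\theta_0<1$, we can fix $T\ge2$ and then an integer $k$ such that $V\df2kw_0+1/T$ satisfies
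\begin{equation}\label{eq: choice}
T<\theta_0^2V,\qquad\Big(1+\frac1T\Big)\Big(\theta_0+\frac1{4\theta_0V^2}\Big)<1 .
\end{equation}
Let $\theta=\theta_n$ be as in Lemma \ref{lem: theta}.

We first choose a good origin. The number $S(\theta)$ is the mean over $z\in\R^n/L$ of
\[
\Sigma(z)\df\sum_{x,x'\in P}\varphi_{w_0}(x-z)\varphi_{w_0}(x'-z)\,e^{\pi i\theta\|x-x'\|^2},
\]
and $|\Sigma|\le\rho_{w_0}^2$. Let $\vre>0$. By Lemmas \ref{lem: theta} and \ref{lem: density}(d), for large $n$ the set where $|\Sigma|\ge e^{-\vre n}$ and $\rho_{w_0}\le e^{\vre n}$ has measure at least $e^{-3\vre n}$. Consider the $2k$ functions of $z$
\begin{equation}\label{eq: aux}
\begin{gathered}
\int\varphi_{w_0-1}(u)\,\rho_1(z+u)^2\,du,\\
\int\varphi_{w_0+w}(u)\,\rho_{\frac{w_0w}{w_0+w}}\Big(z+\frac{w_0u}{w_0+w}\Big)^2du\qquad(w=jw_0-1,\ 1\le j<2k).
\end{gathered}
\end{equation}
By Lemma \ref{lem: density}(a) each has mean at most $B$. So all of them are at most $e^{4\vre n}$ at some point of the above set. Letting $\vre\to0$ slowly and translating $P$, we may assume that $|\Sigma(0)|\ge e^{-o(n)}$, that $\rho_{w_0}(0)^{\pm1}\le e^{o(n)}$, and that the functions \eqref{eq: aux} are at most $e^{o(n)}$ at $z=0$.

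Let $X,X',X_1,\ldots,X_{2k}$ be independent random points of $P$, each equal to $x$ with probability $\varphi_{w_0}(x)/\rho_{w_0}(0)$. Put
\[
W\df-X_2+X_3-\cdots-X_{2k},\qquad U\df X_1+W,
\]
and let $U'$ be an independent copy of $U$. With $a(x)=e^{\pi i\theta\|x\|^2}$ we have
\[
\beta\df\big|\E\,a(X)a(X')\,e(-\theta\langle X,X'\rangle)\big|=\frac{|\Sigma(0)|}{\rho_{w_0}(0)^2}\ge e^{-o(n)} .
\]
By H\"older's inequality,
\[
\beta^{2k}\le\E_{X'}\big|\E_X\,a(X)e(-\theta\langle X,X'\rangle)\big|^{2k}\le\E_U\big|\E_{X'}\,e(\theta\langle U,X'\rangle)\big| .
\]
A second application gives
\begin{equation}\label{eq: amplified}
\E\,e(\theta\langle U,U'\rangle)\ge\beta^{4k^2}\ge e^{-o(n)} .
\end{equation}

We now show that, after removing a negligible part, the law of $U$ satisfies the hypothesis of Lemma \ref{lem: sieve}. The convolution of $\varphi_w$ with the law of $X$ has density
\[
\rho_{w_0}(0)^{-1}\,\varphi_{w_0+w}(u)\,\rho_{\frac{w_0w}{w_0+w}}\Big(\frac{w_0u}{w_0+w}\Big).
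\]
For the values of $w$ in \eqref{eq: aux} this is $\preccurlyeq\varphi_{w_0+w}$, and by reflection the same holds for $-X$. Let $q$ be the convolution of $\varphi_{w_0-1}$ with the law of $W$. By induction,
\[
q\preccurlyeq\varphi_{2kw_0-1}.
\]
Couple $X_1$ with a random vector $Y$, the pair being independent of $W$, so that $(X_1,Y)$ has density
\[
\rho_{w_0}(0)^{-1}\,\varphi_1(x-y)\,\varphi_{w_0-1}(y)\qquad(x\in P,\ y\in\R^n).
\]
The law of $Y$ is $\rho_{w_0}(0)^{-1}\rho_1\varphi_{w_0-1}\preccurlyeq\varphi_{w_0-1}$. So the law of $Y+W$ is $\preccurlyeq q\preccurlyeq\varphi_{2kw_0-1}$. Fix $\vre>0$ and let
\[
\mathcal G\df\{u:q(u)\le e^{\vre n}\varphi_{2kw_0-1}(u)\}.
\]
Since $\int q=1$, the complement of $\mathcal G$ has $\varphi_{2kw_0-1}$-measure at most $e^{-\vre n}$. Hence the probability that $Y+W\notin\mathcal G$ is negligible.

Let $\tau$ be the law of $U$ restricted to the event $Y+W\in\mathcal G$. Completing the square and using Lemma \ref{lem: density}(c), we have for all $y,y'$,
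\[
\sum_{x\in P}\varphi_1(x-y)\,e^{-\pi T\|x-y'\|^2}\le2\Big(1+\frac1T\Big)^{n/2}\varphi_{1+1/T}(y'-y).
\]
Take $y'=u-W$, and integrate over $y$ and $W$ subject to $y+W\in\mathcal G$. This gives
\begin{align*}
\int e^{-\pi T\|u-u'\|^2}d\tau(u')
&\le\frac{2(1+1/T)^{n/2}}{\rho_{w_0}(0)}\int_{\mathcal G}\varphi_{1+1/T}(u-u')\,q(u')\,du'\\
&\le e^{\vre n+o(n)}\Big(1+\frac1T\Big)^{n/2}\varphi_V(u).
\end{align*}
By Lemma \ref{lem: sieve}, up to a negligible error,
\[
\big|\E\,e(\theta\langle U,U'\rangle)\big|\le e^{\vre n+o(n)}\Big(1+\frac1T\Big)^{n/2}\Big(\theta_0+\frac1{4\theta_0V^2}\Big)^{n/2}.
\]
By \eqref{eq: choice} the right side is negligible when $\vre$ is small. This contradicts \eqref{eq: amplified}.
\end{proof}

\end{document}
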